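\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\CPIC}{\mathrm{C}_{\mathrm{PIC1}}}

\begin{document}

\title[Volumic scalar curvature of limit spaces]
{Volumic scalar curvature of limit spaces with almost WPIC1 curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


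\begin{abstract}
Gromov defined lower scalar curvature bounds on metric spaces through the volume of small balls. We prove that, on non-collapsed limit spaces with almost WPIC1 curvature, such a bound holds if and only if it holds along the Ricci flow coming out of the space. In dimension three this covers all uniformly non-collapsed Ricci limit spaces. It follows that on these spaces Gromov's condition is closed under Gromov-Hausdorff convergence, that it need only be checked almost everywhere, and that it implies the rigidity theorems of Geroch and Llarull type.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

On a smooth Riemannian manifold $(M^n,g)$, the scalar curvature can be read off from the volume of small balls \cite{Gray}:
\begin{equation}\label{eqn:Gray}
\frac{\Vol B(x,r)}{\omega_nr^n}=1-\frac{\scal(x)}{6(n+2)}\,r^2+O(r^4).
\end{equation}
The left-hand side makes sense on any metric space $X$ with its $n$-dimensional Hausdorff measure $\mathcal H^n$. We set
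\[
\theta(x,r):=\frac{\mathcal H^n(B(x,r))}{\omega_nr^n},\qquad
q(x,r):=\frac{6(n+2)}{r^2}\big(1-\theta(x,r)\big),
\]
and call $\Sc(x):=\liminf_{r\to0}q(x,r)$ the {\sl volumic scalar curvature} of $X$ at $x$.

Gromov \cite{Gromov101,GromovDozen} proposed the inequality $\Sc\geq\sigma$ as a definition of a lower scalar curvature bound on singular spaces, with continuous metrics and spaces of curvature bounded below as the main test cases. He raised two problems about it. Is the inequality preserved under limits? Does it have the consequences known in the smooth case, such as the non-existence of positive scalar curvature on tori and Llarull's theorem? Both are difficult because the definition is infinitesimal. The radius below which the volume comparison holds may degenerate along a sequence, and the comparison provides no differential inequality to which minimal surfaces or Dirac operators could be applied.

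When the limit is smooth, scalar curvature lower bounds survive $C^0$ convergence by the work of Gromov \cite{Gromov2014} and Bamler \cite{Bamler2016}; see Mazurowski--Yao \cite{MY} for a weaker mode of convergence. Convergence of distances alone is not enough, as shown by Lee--Topping \cite{LeeToppingLimits}. For continuous metrics, Burkhardt-Guim \cite{BG} gave a different definition in terms of the Ricci flow. On the volumic side, Deng \cite{Deng} proved a stability result which assumes a uniform lower bound on the comparison radius, and Kapovitch--Lytchak--Petrunin \cite{KLP} considered $q(\cdot,r)\,d\mathcal H^n$ as a measure on Alexandrov spaces. Lebedeva--Petrunin \cite{LP} proved weak convergence of curvature tensors under a lower sectional curvature bound, and Wang--Xie--Zhu--Zhu \cite{WXZZ} studied Ricci limit spaces whose approximating manifolds have positive scalar curvature. To our knowledge, both of Gromov's problems were open for Ricci limit spaces, already in dimension three. The purpose of this work is to solve them there, and in every dimension under a lower bound on PIC1 curvature.

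Let $n\geq3$. Recall that $\CPIC$ is the cone of algebraic curvature tensors which are non-negative on simple isotropic complex bivectors. For $n=3$ it is the cone of non-negative Ricci curvature. We write $\Id$ for the curvature tensor of the unit sphere.

\begin{defn}
Let $\mathcal M(n,K,v)$ be the class of complete connected $n$-manifolds with $\Rm+K\,\Id\in\CPIC$ and $\Vol B(x,1)\geq v>0$ for all $x$. Let $\mathcal X(n,K,v)$ be the class of their pointed Gromov-Hausdorff limits.
\end{defn}

Thus $\mathcal X(3,K,v)$ consists of the limits of uniformly non-collapsed three-manifolds with $\Ric\geq-2K$. By Simon--Topping \cite{ST} for $n=3$ and Lai \cite{Lai} in general (see also \cite{BCW}), there are $\alpha\geq1$ and $T\leq1$, depending only on $n,K,v$, such that every $X\in\mathcal X(n,K,v)$ is the initial space of a complete Ricci flow $g(t)$ on some $M^n\times(0,T]$ with
\begin{equation}\label{eqn:adm}
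|\Rm(g(t))|\leq\alpha t^{-1},\qquad \inj(g(t))\geq\sqrt{\alpha^{-1}t},\qquad \Rm(g(t))+\alpha\,\Id\in\CPIC.
\end{equation}
Here the {\sl initial space} is $(M,d_0)$, where $d_0=\lim_{t\to0}d_{g(t)}$. We call a complete flow {\sl admissible} if it satisfies \eqref{eqn:adm} for some $\alpha\geq1$ and $T\leq1$.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $X\in\mathcal X(n,K,v)$ and $\sigma\in\R$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Sc\geq\sigma$ at $\mathcal H^n$-almost every point of $X$.
\item[(b)] For every $\e>0$ there is $r_0>0$ such that, for all $x\in X$ and $0<r\leq r_0$,
\[
\mathcal H^n(B(x,r))\leq\omega_nr^n\Big(1-\frac{\sigma-\e}{6(n+2)}\,r^2\Big).
\]
\item[(c)] Some, equivalently every, admissible flow with initial space $X$ has $\scal(g(t))\geq\sigma$ for all $t$.
\item[(d)] For some $K'$ and $v'$, the space $X$ is a pointed Gromov-Hausdorff limit of manifolds in $\mathcal M(n,K',v')$ with $\scal\geq\sigma$.
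\end{enumerate}
Moreover, the radius in (b) can be chosen to depend only on $n,K,v,\sigma,\e$.
\end{thm}

The last assertion has content even when $X$ is smooth, since the error term in \eqref{eqn:Gray} is not controlled by $K$ and $v$. It answers the first problem.

\begin{cor}\label{cor:closed}
Suppose $X_i\in\mathcal X(n,K,v)$ converge to $X$ in the pointed Gromov-Hausdorff sense and $\Sc\geq\sigma$ almost everywhere on each $X_i$. Then $\Sc\geq\sigma$ at every point of $X$.
\end{cor}

The implication from (a) to (c) answers the second.

\begin{thm}\label{thm:rigid}
Let $X\in\mathcal X(n,K,v)$ be compact.
\begin{enumerate}
\item[(i)] If $\Sc\geq0$ almost everywhere, then $X$ is either isometric to a smooth Ricci flat manifold or homeomorphic to a manifold of positive scalar curvature. If in addition $X$ is homeomorphic to a torus, then it is flat.
\item[(ii)] If $X$ is spin and $\Sc\geq n(n-1)$ almost everywhere, then every $1$-Lipschitz map $X\to\mathbb S^n$ of non-zero degree is an isometry.
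\end{enumerate}
\end{thm}

Some lower curvature bound is needed for these almost-everywhere statements, since a surface of genus two carries a metric which is flat away from one point. We do not treat general continuous metrics, general Alexandrov spaces, or general Ricci limit spaces of dimension $n\geq4$.

Our method starts from an idea of Chan--Lavoyer--Lee \cite{CLL}. Along a flow with almost WPIC1 curvature, the scalar curvature dominates the other curvature terms. It then suffices to control it in space-time, where its integral is the volume lost by the flow and can be coupled with the heat kernel. They use this to compare two nearby flows. We use it to compare a flow with its own initial space, to the precision $o(r^2)$ which $\Sc$ requires. The other ingredient is the observation that, up to an error quadratic in the curvature, the volume deficit of a ball is an average of the scalar curvature with a {\sl positive} weight. Positivity lets us bound the curvature by the volume deficit, and an iteration in time makes the quadratic error negligible.

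From now on $C$ and $c$ are positive constants which depend only on $n$ and $\alpha$ unless stated otherwise, and $\Box=\partial_t-\Delta_{g(t)}$.

\section{A volume formula under bounded curvature}\label{sec:static}

The volume of a geodesic ball depends at first sight on the radial Ricci curvature. The Pohozaev identity of Schoen \cite{Schoen} converts this into scalar curvature. It is important for us that no derivative of the curvature enters the error.

\begin{prop}\label{prop:static}
Let $g$ be a smooth metric on the closed ball $B_r\subset\R^n$ for which the standard coordinates are normal coordinates at the origin. Suppose $|\Rm|\leq b$ and $br^2\leq1$. For a function $\varphi$, write
\[
\overline\varphi(\rho):=\frac1{\omega_n\rho^n}\int_{B_\rho}\varphi\,d\mathrm{vol}_g .
\]
Then, with an implied constant depending only on $n$,
\begin{equation}\label{eqn:static}
\frac{\Vol_g(B_r)}{\omega_nr^n}=1-\frac{r^2}{2(n-1)}\int_0^1\lambda^2(1-\lambda^{n-1})\,\overline{\scal}(\lambda r)\,d\lambda+O(b^2r^4).
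\end{equation}
\end{prop}

The weight has total mass $\frac1{2(n-1)}\int_0^1\lambda^2(1-\lambda^{n-1})\,d\lambda=\frac1{6(n+2)}$, in agreement with \eqref{eqn:Gray}.

\begin{proof}
By scaling we take $r=1$. In polar coordinates write $d\mathrm{vol}_g=e^j\rho^{n-1}d\rho\,d\omega$ and
\[
\nabla^2\rho=\rho^{-1}(g-d\rho\otimes d\rho)+A .
\]
Hessian comparison gives $|A|\leq Cb\rho$. Since $\operatorname{tr}A=\partial_\rho j$, we also have $|j|\leq Cb\rho^2$. The traced Riccati equation reads
\begin{equation}\label{eqn:Riccati}
\partial_\rho^2(\rho j)=-\rho\Ric(\partial_\rho,\partial_\rho)-\rho|A|^2 .
\end{equation}
Let $J(\rho)$ and $P(\rho)$ be the averages of $j$ and of $\Ric(\partial_\rho,\partial_\rho)$ with respect to $d\omega$, and put $S=\overline{\scal}$.

The tensor $E=\Ric-\frac12\scal\cdot g$ is divergence free, and $\nabla^2(\rho^2/2)=g+\rho A$. Hence
\[
\rho\int_{\partial B_\rho}E(\partial_\rho,\partial_\rho)=\int_{B_\rho}\langle E,g+\rho A\rangle
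=\Big(1-\frac n2\Big)\omega_n\rho^nS+O(b^2\rho^{n+2}).
\]
On the left-hand side we substitute
\[
\int_{\partial B_\rho}\Ric(\partial_\rho,\partial_\rho)=n\omega_n\rho^{n-1}\big(P+O(b^2\rho^2)\big),\qquad
\int_{\partial B_\rho}\scal=\omega_n\rho^{n-1}(nS+\rho S').
\]
This gives $nP=S+\frac12\rho S'+O(b^2\rho^2)$, that is, $\rho P=\frac1{2n}(\rho^2S)'+O(b^2\rho^3)$. Averaging \eqref{eqn:Riccati} and integrating twice from $\rho=0$, we find
\[
J(\rho)=-\frac1{2n\rho}\int_0^\rho\lambda^2S(\lambda)\,d\lambda+O(b^2\rho^4).
\]
Finally $e^j=1+j+O(b^2)$, so
\[
\frac{\Vol_g(B_1)}{\omega_n}=1-\frac12\int_0^1\rho^{n-2}\int_0^\rho\lambda^2S(\lambda)\,d\lambda\,d\rho+O(b^2).
\]
Exchanging the order of integration yields \eqref{eqn:static}.
\end{proof}

\section{Space-time estimates for the scalar curvature}\label{sec:spacetime}

In this section, $g(t)$ is a complete Ricci flow on $M\times(0,1]$ such that, for some $\delta\in[0,1]$,
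\begin{equation}\label{eqn:type}
|\Rm|\leq\alpha t^{-1},\qquad\inj\geq\sqrt{\alpha^{-1}t},\qquad\Rm+\alpha\delta\,\Id\in\CPIC .
\end{equation}
If $g(t)$ satisfies \eqref{eqn:type} with $\delta=1$ and $r\leq1$, then $r^{-2}g(r^2t)$ satisfies it with $\delta=r^2$.

We write $d_t$, $B_t$ and $\mu_t$ for the distance, balls and volume measure of $g(t)$. The symbols $B(x,\rho)$, $\theta$, $q$ and $\mu_0:=\mathcal H^n$ refer to the initial space. Put
\[
u:=\scal+\big(n(n-1)\alpha+1\big)\delta\ \geq\ \delta .
\]
A tensor in $\CPIC$ has non-negative Ricci curvature, and its norm is bounded by a dimensional multiple of its scalar curvature \cite[Lemma A.2]{LeeToppingPIC1}. Therefore
\begin{equation}\label{eqn:u}
\Ric\geq-C\delta,\qquad|\Rm|\leq Cu,\qquad0\leq\Box u=2|\Ric|^2\leq Ct^{-1}u .
\end{equation}

\subsection{Distances and volumes}

We use the volume convergence theorem \cite{Colding}, \cite[Theorem 5.9]{CC97}: along a non-collapsed sequence with a lower Ricci bound, the volume measures converge to $\mathcal H^n$, and so do the volumes of balls. By a diagonal argument, the same holds for sequences of limit spaces.

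\begin{lma}\label{lma:basic}
There is $L(n,\alpha)\geq1$ such that the following hold for $0\leq s\leq t\leq1$.
\begin{enumerate}
\item[(i)] $d_s-C\sqrt t\leq d_t\leq e^{C\delta(t-s)}d_s$ and $\mu_t\leq e^{C\delta(t-s)}\mu_s$.
\item[(ii)] For every bounded Borel set $E$,
\[
\mu_0(E)=\mu_t(E)+\int_0^t\int_E\scal\,d\mu_{\tau}\,d\tau .
\]
\item[(iii)] $\mu_t(B(x,L\sqrt t))\geq ct^{n/2}$, and $c\rho^n\leq\mu_0(B(x,\rho))\leq C\rho^n$ for $\rho\leq1$.
\item[(iv)] $\theta(x,\rho')\leq\theta(x,\rho)+C\delta(\rho'^2-\rho^2)$ for $0<\rho\leq\rho'\leq2$.
\end{enumerate}
\end{lma}

\begin{proof}
The distance estimates are \cite[Lemma 3.1]{ST}, which also shows that $d_0$ exists and induces the topology of $M$. They give $B_t(x,\sqrt t)\subset B(x,L\sqrt t)$ for a suitable $L$, and the first bound in (iii) follows from \eqref{eqn:type}.

Since $\partial_t\,d\mu_t=-\scal\,d\mu_t$, the measures $e^{-C\delta s}\mu_s$ increase as $s\downarrow0$. In particular $(M,d_s)\to(M,d_0)$ without collapsing. Volume convergence identifies the monotone limit of these measures with $\mu_0$. This proves the rest of (i), and (ii) follows by integration in time. The remaining statements follow from (i), the first bound in (iii), and the Bishop-Gromov inequality, which passes to the initial space.
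\end{proof}

By Hamilton's compactness theorem \cite{Hamilton}, a pointed sequence of flows satisfying \eqref{eqn:type} with $\delta\to0$ subconverges smoothly for $t>0$ to a flow satisfying \eqref{eqn:type} with $\delta=0$. By Lemma~\ref{lma:basic}(i), the comparison maps are also Gromov-Hausdorff approximations of the initial spaces on bounded sets. We suppress the index of such sequences, and a statement about {\sl late} members refers to all sufficiently large indices.

\subsection{Coupling the scalar curvature with the heat kernel}

\begin{lma}\label{lma:Harnack}
Let $\delta>0$ and $\Lambda\geq2$. If $t/\Lambda\leq s\leq t/2$ and $d_0(y,z)\leq\Lambda\sqrt t$, then $u(z,s)\leq C(n,\alpha,\Lambda)\,u(y,t)$.
\end{lma}

\begin{proof}
By \eqref{eqn:u}, $u$ is a positive solution of $\Box u=Vu$ with $0\leq V\leq C/t$. After scaling by $t^{-1}$, the flow on $[t/(2\Lambda),t]$ has uniformly bounded geometry and the potential $V$ is bounded. The claim is the classical parabolic Harnack inequality, applied along a chain of balls.
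\end{proof}

Let $H(y,t;z,s)$ be the heat kernel of $\Box$. It has total mass one with respect to $d\mu_s(z)$. If $w\geq0$ is bounded on compact time intervals and $\Box w\geq0$, then
\begin{equation}\label{eqn:super}
w(y,t)\geq\int_MH(y,t;z,s)\,w(z,s)\,d\mu_s(z),\qquad0<s<t .
\end{equation}
Since $\scal\geq-C$, the kernel $H$ is at most a constant multiple of the kernel of $\Box-\scal$. Thus \cite[Proposition 3.1]{BCW} gives
\begin{equation}\label{eqn:Gauss}
H(y,t;z,s)\leq\frac C{(t-s)^{n/2}}\exp\Big(-\frac{d_s^2(y,z)}{C(t-s)}\Big).
\end{equation}
In the other direction, Perelman's bound by the reduced distance \cite[Corollary 9.5]{Perelman} (see \cite{CTY} for the non-compact case) implies that, for any path $\gamma$ with $\gamma(s)=z$ and $\gamma(t)=y$,
\begin{equation}\label{eqn:Perelman}
H(y,t;z,s)\geq\frac1{(4\pi(t-s))^{n/2}}\exp\Big(-\frac12\int_s^t\big(\scal_++|\dot\gamma|^2\big)\,d\tau\Big).
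\end{equation}

The next lemma bounds the curvature at all earlier times by its size at one time, with a loss which is integrable at $t=0$.

\begin{lma}\label{lma:back}
Let $w$ be as in \eqref{eqn:super}, and let $E$ be a Borel set such that $\scal(z,\tau)\leq1/(2\tau)$ for all $z\in E$ and $\tau\leq t/2$. Then for $0<s\leq t/2$, $y\in M$ and $\Lambda\geq1$,
\begin{equation}\label{eqn:back1}
\int_{E\cap B(y,\Lambda\sqrt t)}w\,d\mu_s\leq C(n,\alpha,\Lambda)\,t^{n/2}\Big(\frac ts\Big)^{1/4}w(y,t).
\end{equation}
Moreover, if $E'$ is the $L\sqrt t$-neighbourhood of $E$ in the initial space, then
\begin{equation}\label{eqn:back2}
\int_Ew\,d\mu_s\leq C\Big(\frac ts\Big)^{1/4}\int_{E'}w\,d\mu_t .
\end{equation}
\end{lma}

\begin{proof}
Let $z\in E$ with $d_0(y,z)<\Lambda\sqrt t$. In \eqref{eqn:Perelman}, take the path which stays at $z$ during $[s,t/2]$ and follows a minimizing $g(t/2)$-geodesic to $y$ during $[t/2,t]$. The first part contributes at most $\frac12\log(t/s)$ to the integral, and the second at most $C\Lambda^2$. Hence
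\[
H(y,t;z,s)\geq c(n,\alpha,\Lambda)\,t^{-n/2}(s/t)^{1/4},
\]
and \eqref{eqn:back1} follows from \eqref{eqn:super}. For \eqref{eqn:back2}, take $\Lambda=L$, integrate \eqref{eqn:back1} over $y\in E'$ with respect to $\mu_t$, and use Fubini's theorem together with Lemma~\ref{lma:basic}(iii).
\end{proof}

\subsection{Almost Euclidean balls}

We now verify the hypothesis of Lemma~\ref{lma:back} where the volume is almost maximal.

\begin{lma}\label{lma:eps}
For every $\e>0$ there is $\eta(n,\alpha,\e)>0$ such that, if $\rho\leq1$, $\delta\leq\eta$ and $\theta(y,\rho)\geq1-\eta$, then $|\Rm|(y,t)\leq\e/t$ for $0<t\leq\eta\rho^2$.
\end{lma}

\begin{proof}
Otherwise there are counterexamples $(y,t)$ with $\eta\to0$. We rescale by $t^{-1}$ and pass to a limit flow $g_\infty$ based at $y$. By Lemma~\ref{lma:basic}(iv), all balls centered at the base point of its initial space have Euclidean volume, so this space is $\R^n$ by \cite{Colding}. By Lemma~\ref{lma:basic}(i), the metric $g_\infty(1)$ has asymptotic cone $\R^n$. Since it has $\Ric\geq0$, it is flat, again by \cite{Colding}. This contradicts $|\Rm(g_\infty(1))|\geq\e$ at the base point.
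\end{proof}

\begin{lma}\label{lma:start}
Consider a pointed sequence of flows satisfying \eqref{eqn:type} with $\delta\to0$ and $\theta(x,1)\to1$. After passing to a subsequence, for each $\kappa\in(0,1)$ there is $t_*>0$ such that:
\begin{enumerate}
\item[(i)] late members satisfy $\scal\leq1/(2t)$ on $B(x,1-\kappa)\times(0,t_*]$;
\item[(ii)] for each fixed $t\in(0,t_*]$, late members satisfy
\[
\int_{B(x,1-\kappa)}u\,d\mu_t\leq t^{n+1}.
\]
\end{enumerate}
\end{lma}

\begin{proof}
Pass to a limit flow $g_\infty$. The unit ball about the base point of its initial space has maximal volume, so with its intrinsic metric it is a Euclidean unit ball \cite{Colding,CC96}. By volume convergence, $\theta(z,\kappa/2)\to1$ uniformly for $z\in B(x,1-\kappa)$. Now (i) follows from Lemma~\ref{lma:eps}.

By Deruelle--Schulze--Simon \cite[Theorem 1.6]{DSS}, a flow with $\Ric\geq-1$ and $|\Rm|\leq\alpha/t$ extends smoothly to $t=0$ wherever its initial space is locally isometric to a smooth Riemannian manifold. So $g_\infty$ extends smoothly over the unit ball, with flat initial metric. The time derivatives of $\Rm$ are universal polynomials in $\Rm$ and its covariant derivatives, hence they all vanish at $t=0$. In particular $|\Rm(g_\infty(t))|=O(t^{n+2})$ on the ball of radius $1-\kappa/2$. After decreasing $t_*$, statement (ii) follows from smooth convergence at time $t$.
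\end{proof}

\section{Volumic scalar curvature and the Ricci flow}\label{sec:main}

Theorem~\ref{thm:main} is a consequence of the following statement about a single flow.

\begin{thm}\label{thm:flow}
Let $g(t)$ be a complete Ricci flow on $M\times(0,T]$, $T\leq1$, satisfying \eqref{eqn:adm}. Let $m:=\inf_{M\times(0,T]}\scal$. Then its initial space has the following properties.
\begin{enumerate}
\item[(A)] For $\sigma\leq m$ and $\e>0$ there is $r_0(n,\alpha,T,\sigma,\e)>0$ such that $q(x,r)\geq\sigma-\e$ for all $x$ and all $r\leq r_0$.
\item[(B)] For every $\e>0$, the set $\{\Sc\leq m+\e\}$ has positive $\mathcal H^n$-measure.
\end{enumerate}
In particular, $\inf\Sc=\operatorname{ess\,inf}\Sc=m$.
\end{thm}

By parabolic scaling we assume $T=1$, so that \eqref{eqn:type} holds with $\delta=1$. Note that $|m|\leq C$.

\subsection{The upper bound on volume}

\begin{proof}[Proof of Theorem~\ref{thm:flow}(A)]
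In this proof, constants may also depend on $\sigma$. Suppose the claim fails along a sequence of flows, points $x$ and radii $r\to0$. After rescaling by $r^{-2}$, we obtain flows satisfying \eqref{eqn:type} with $\delta=r^2\to0$ and
\begin{equation}\label{eqn:contra}
w:=\scal-\sigma\delta\geq0,\qquad\theta(x,1)>1-\frac{(\sigma-\e)\delta}{6(n+2)} .
\end{equation}
By Lemma~\ref{lma:basic}(iv),
\begin{equation}\label{eqn:BG}
\theta(x,\rho)\geq1-C\delta\qquad\text{for }0<\rho\leq1 .
\end{equation}
Write $B(\rho)=B(x,\rho)$ and $N=n+1$. Fix $\kappa\in(0,1/4)$ and take $t_*$ from Lemma~\ref{lma:start}. We will decrease $t_*$ finitely many times, in terms of $n,\alpha,\sigma$. The constants $C$ and $c$ do not depend on $\kappa$ or $t_*$.

\smallskip
{\bf Step 1.} {\sl Consider a late member of the sequence. Suppose that $\frac12\leq\rho\leq1-\kappa$, $t\leq t_*$ and}
\begin{equation}\label{eqn:hyp}
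\delta\leq t^N,\qquad\int_{B(\rho)}u\,d\mu_t\leq t^N .
\end{equation}
{\sl Put $s=t/4$, $\rho_1=\rho-t^{1/8}$ and $\rho_2=\rho-3t^{1/8}$. Then}
\begin{equation}\label{eqn:step}
\theta(x,\rho_1)+c\,t^{1/4}\int_{B(\rho_2)}w\,d\mu_s\leq1-\frac{\sigma\delta\rho_1^2}{6(n+2)}+Ct^{N+1}.
\end{equation}

Let $E=B(\rho-L\sqrt t)$. By Lemma~\ref{lma:basic}(i), there is $\varrho$ with $\rho_1\leq\varrho\leq\rho_1+C\delta t$ such that, if $t_*$ is small,
\[
B(\rho_1)\subset B_s(x,\varrho)\subset E,\qquad B(\rho_2)\subset B_s(x,\rho_1-t^{1/8}).
\]

We first bound the volume lost before time $s$. By Lemma~\ref{lma:start}(i), we can apply \eqref{eqn:back2} to $u$, which gives
\[
\int_0^s\int_Eu\,d\mu_\tau\,d\tau\leq Ct^N\int_0^s(t/\tau)^{1/4}d\tau\leq Ct^{N+1}.
\]
Hence, by Lemma~\ref{lma:basic}(ii),
\begin{equation}\label{eqn:loss}
\mu_0(B(\rho_1))\leq\mu_s(B_s(x,\varrho))+Ct^{N+1}.
\end{equation}

Next we bound the curvature at time $s$. For $z\in E$ and $y\in B(z,L\sqrt t)\subset B(\rho)$, Lemma~\ref{lma:Harnack} gives $u(z,s)\leq Cu(y,t)$. Averaging over $y$ and using \eqref{eqn:u}, we obtain
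\[
|\Rm(g(s))|\leq b:=Ct^{N-n/2}\quad\text{on }E .
\]
Since $N=n+1$, we have $b^2+\delta b\leq Ct^{N+1}$. We may assume $b\leq1$.

Now apply Proposition~\ref{prop:static} to the pull-back of $g(s)$ by $\exp_x$, on the ball of radius $\varrho$ in $T_xM$. This metric is smooth, as there are no conjugate points at this distance. Passing to the pull-back can only increase the volume of a ball and the integral of $w\geq0$ over it. We have $\overline{\scal}=\sigma\delta(1+O(b))+\overline w$. For $\lambda\geq1-t^{1/8}$ we have $\lambda\varrho\geq\rho_1-t^{1/8}$, and so
\[
\overline w(\lambda\varrho)\geq c\int_{B(\rho_2)}w\,d\mu_s .
\]
The weight $\lambda^2(1-\lambda^{n-1})$ is non-negative, and its integral over $[1-t^{1/8},1]$ is at least $ct^{1/4}$. Therefore
\[
\frac{\mu_s(B_s(x,\varrho))}{\omega_n\varrho^n}\leq1-\frac{\sigma\delta\varrho^2}{6(n+2)}-c\,t^{1/4}\int_{B(\rho_2)}w\,d\mu_s+Ct^{N+1}.
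\]
Combining this with \eqref{eqn:loss} and $\varrho-\rho_1\leq Ct^{N+1}$ proves \eqref{eqn:step}.

\smallskip
{\bf Step 2.} {\sl If in addition $\delta\leq t^{N+1/2}$, then \eqref{eqn:hyp} holds with $(\rho,t)$ replaced by $(\rho_2,t/4)$.}

Indeed, $u\leq w+C\delta$. So \eqref{eqn:step} and \eqref{eqn:BG} give
\[
\int_{B(\rho_2)}u\,d\mu_s\leq Ct^{-1/4}\big(\delta+t^{N+1}\big)\leq Ct^{N+1/4}.
\]
If $t_*$ is small, both this quantity and $\delta$ are at most $(t/4)^N$.

\smallskip
{\bf Step 3.} Fix $t_0\leq t_*$ so small that the times $t_j=4^{-j}t_0$ satisfy $3\sum_jt_j^{1/8}\leq\kappa$. By Lemma~\ref{lma:start}(ii), late members satisfy \eqref{eqn:hyp} with $(\rho,t)=(1-\kappa,t_0)$. Take such a member, and let $j$ be the first index with $t_j^{N+1/2}<\delta$. Applying Step 2 a total of $j$ times, we find that \eqref{eqn:hyp} holds with $t=t_j$ and some $\rho\geq1-2\kappa+3t_j^{1/8}$. We apply Step 1 once more and discard the integral. Since $t_j^{N+1}\leq\delta\,t_j^{1/2}\leq\kappa\delta$, we obtain
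\[
\theta(x,\rho_1)\leq1-\frac{\sigma\delta\rho_1^2}{6(n+2)}+C\kappa\delta
\]
for some $\rho_1\in[1-2\kappa,1]$. Lemma~\ref{lma:basic}(iv) now gives
\[
\theta(x,1)\leq1-\frac{\sigma\delta}{6(n+2)}+C\kappa\delta .
\]
If $\kappa$ was chosen small in terms of $\e$, this contradicts \eqref{eqn:contra}.
\end{proof}

\subsection{The lower bound on volume}

To bound the volume of an initial ball from below, we must also control how much the flow shortens distances. We do this on average over the center, by applying the segment inequality at each time. This use of the segment inequality along a Ricci flow goes back at least to Tian--Wang \cite{TianWang}.

\begin{lma}\label{lma:local}
Let $g(t)$ and $m$ be as in Theorem~\ref{thm:flow}, with $T=1$. For every $\e>0$ there is $\beta>0$ such that, if $r\leq\beta$ and $\scal(y,r^2)\leq m+\beta$, then
\[
\mu_0\big(\{x\in B(y,r):q(x,r)\leq m+\e\}\big)\geq\tfrac14\omega_nr^n .
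\]
\end{lma}

\begin{proof}
Suppose the claim fails along a sequence with $\beta\to0$. After rescaling by $r^{-2}$, we obtain flows satisfying \eqref{eqn:type} with $\delta=r^2\to0$ and
\[
w:=\scal-m\delta\geq0,\qquad w(y,1)=o(\delta),\qquad u(y,1)\leq C\delta .
\]

By Lemma~\ref{lma:Harnack} and \eqref{eqn:u}, for every $\Lambda\geq2$,
\begin{equation}\label{eqn:small}
|\Rm|\leq C(n,\alpha,\Lambda)\,\delta\quad\text{on }B(y,\Lambda)\times[\Lambda^{-1},\tfrac12].
\end{equation}
So a subsequence converges to a flow which is flat, and hence static, on $(0,\frac12]$. The limit has Euclidean volume growth, by Lemma~\ref{lma:basic}(iii) for the unscaled flow. It is therefore $\R^n$. Put $E=B(y,20)$. By volume convergence, $\theta(z,1)\to1$ uniformly for $z\in E$. Lemma~\ref{lma:eps} and \eqref{eqn:small} then show that late members satisfy $\scal\leq1/(2\tau)$ on $E$ for all $\tau\leq\frac12$. Applying \eqref{eqn:back1} with $t=1$ to $u$ and to $w$, we get
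\begin{equation}\label{eqn:L1}
\int_Eu\,d\mu_\tau\leq C\tau^{-1/4}\delta,\qquad\int_Ew\,d\mu_\tau\leq\tau^{-1/4}o(\delta),\qquad0<\tau\leq\tfrac12 .
\end{equation}

Fix a small $s>0$. From now on, the $o(\delta)$ terms may depend on $s$, but the constants $C$ do not.

We first compute volumes at time $s$. Let $x\in B(y,1)$ and $\rho\in[1,2]$. By smooth convergence to $\R^n$, late members have $\inj_{g(s)}(x)>2$. By \eqref{eqn:small}, Proposition~\ref{prop:static} applies to $B_s(x,\rho)\subset E$ with $b\leq C_s\delta$. By \eqref{eqn:small} and \eqref{eqn:L1},
\[
0\leq\overline w(\lambda\rho)\leq\min\{C_s\delta,\ \lambda^{-n}o(\delta)\}.
\]
Consequently, uniformly in $x$ and $\rho$,
\begin{equation}\label{eqn:times}
\frac{\mu_s(B_s(x,\rho))}{\omega_n\rho^n}=1-\frac{m\delta\rho^2}{6(n+2)}+o(\delta).
\end{equation}

We next compare $d_s$ with $d_0$ on $A:=B(y,4)$. Let $D:=(d_0-d_s)_+$, and let $\mathcal F_\tau(x,z)$ be the infimum of $\int_\gamma u(\cdot,\tau)$ over minimizing $g(\tau)$-geodesics $\gamma$ from $x$ to $z$. At any time at which $d_\tau(x,z)$ is differentiable, its derivative equals $-\int_\gamma\Ric(\gamma',\gamma')$ for each such $\gamma$. So \eqref{eqn:u} gives
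\[
D(x,z)\leq C\int_0^s\mathcal F_\tau(x,z)\,d\tau .
\]
For $\tau\leq s$ and late members, minimizing $g(\tau)$-geodesics between points of $A$ lie in $B_\tau(y,10)\subset E$. The segment inequality of Cheeger--Colding \cite[Theorem 2.11]{CC96} yields
\[
\int_{A\times A}\mathcal F_\tau\,d\mu_\tau\,d\mu_\tau\leq C\int_Eu\,d\mu_\tau .
\]
Using $\mu_s\leq2\mu_\tau$ and \eqref{eqn:L1}, we conclude that
\[
\int_{A\times A}D\,d\mu_s\,d\mu_s\leq Cs^{3/4}\delta .
\]
Since $B(y,1)\supset B_s(y,1-C\sqrt s)$, we have $\mu_s(B(y,1))\geq\frac23\omega_n$ if $s$ is small and the member is late. By Chebyshev's inequality, there is $Z\subset B(y,1)$ with $\mu_s(Z)\geq\frac12\omega_n$, hence $\mu_0(Z)\geq\frac14\omega_n$, such that
\[
\int_AD(x,\cdot)\,d\mu_s\leq Cs^{3/4}\delta\qquad\text{for all }x\in Z .
\]

Let $x\in Z$. For $\rho\in[1,2]$, a point $z$ of $B_s(x,\rho)\setminus B(x,\rho)$ lies in $A$ and satisfies $d_s(x,z)<\rho\leq d_s(x,z)+D(x,z)$. By Fubini's theorem,
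\[
\int_1^{1+s^{3/8}}\mu_s\big(B_s(x,\rho)\setminus B(x,\rho)\big)\,d\rho\leq Cs^{3/4}\delta .
\]
Choose $\rho$ in this interval for which the integrand is at most $Cs^{3/8}\delta$. Then $\mu_0\geq e^{-C\delta s}\mu_s$ and \eqref{eqn:times} give
\[
\theta(x,\rho)\geq1-\frac{m\delta}{6(n+2)}-Cs^{3/8}\delta-o(\delta).
\]
By Lemma~\ref{lma:basic}(iv), the same bound holds for $\theta(x,1)$ with a larger $C$. In terms of the unscaled flow, this says that
\[
q(x,r)\leq m+Cs^{3/8}+o(1)\qquad\text{for all }x\in Z .
\]
Taking $s$ small in terms of $\e$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}(B)]
Take $\beta$ from Lemma~\ref{lma:local}, and choose $(x_1,t_1)$ with $\scal(x_1,t_1)\leq m+\beta/4$. For $t\leq t_1/2$, consider the probability measure
\[
d\nu_t=H(x_1,t_1;\cdot,t)\,d\mu_t .
\]
Applying \eqref{eqn:super} to $\scal-m$ gives $\nu_t(\{\scal(\cdot,t)>m+\beta\})\leq\frac14$. By \eqref{eqn:Gauss} and volume comparison, there is $\Lambda$ independent of $t$ with $\nu_t(B(x_1,\Lambda))\geq\frac34$. The density of $\nu_t$ is at most $Ct_1^{-n/2}$, and $\mu_t\leq C\mu_0$. Hence the sets
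\[
E_r:=\{y\in B(x_1,\Lambda):\scal(y,r^2)\leq m+\beta\}
\]
satisfy $\mu_0(E_r)\geq c\,t_1^{n/2}$ for all small $r$.

By Lemma~\ref{lma:basic}(iii), a maximal $2r$-separated subset of $E_r$ has at least $c\,t_1^{n/2}r^{-n}$ points. The $r$-balls about these points are disjoint, and Lemma~\ref{lma:local} applies to each of them. Thus
\[
Z_r:=\{x\in B(x_1,\Lambda+1):q(x,r)\leq m+\e\}
\]
has $\mu_0(Z_r)\geq c\,t_1^{n/2}$ for all small $r$. These sets lie in a fixed set of finite measure, so the same lower bound holds for $\bigcap_k\bigcup_{j\geq k}Z_{1/j}$. On this set we have $\Sc\leq m+\e$.
\end{proof}

\subsection{Equivalence and closedness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (a) holds, then every admissible flow with initial space $X$ has $\scal\geq\sigma$, by Theorem~\ref{thm:flow}(B). If some admissible flow has $\scal\geq\sigma$, then (b) holds by Theorem~\ref{thm:flow}(A). Clearly (b) implies (a). Since an admissible flow exists, the statements (a), (b) and both forms of (c) are equivalent. Using the flow in \eqref{eqn:adm}, for which $\alpha$ and $T$ depend only on $n,K,v$, we obtain the asserted dependence of $r_0$.

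If (c) holds, the time slices $(M,g(t))$ lie in a fixed class $\mathcal M(n,\alpha,v')$ by Lemma~\ref{lma:basic}, and they converge to $X$ as $t\to0$. This is (d). Conversely, the manifolds in (d) satisfy (a) by \eqref{eqn:Gray}. They therefore satisfy (b) with a common radius $r_0(n,K',v',\sigma,\e)$, and (b) passes to $X$ by volume convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The spaces $X_i$ satisfy (b) with a radius independent of $i$. By volume convergence $X$ satisfies (b) as well, so $\Sc\geq\sigma$ everywhere.
\end{proof}

\begin{rem}
The argument does not need the flow out of $X$ to be unique, because Theorem~\ref{thm:flow} applies to every admissible flow separately.
\end{rem}

\section{Rigidity by smoothing}\label{sec:rigid}

We finally deduce Theorem~\ref{thm:rigid}. In part (ii), the strategy of evolving the map by the harmonic map heat flow is that of Lee--Tam \cite{LeeTam}, and the initial smoothing of the map is taken from Flower--Lee--Schulze \cite{FLS}. The new input is the lower bound on $\scal(g(t))$.

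\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $g(t)$ be an admissible flow on $M\times(0,T]$ with initial space $X$. The manifold $M$ is closed and homeomorphic to $X$.

(i) By Theorem~\ref{thm:main}, $\scal(g(t))\geq0$. If $\scal(g(T))$ is not everywhere positive, then the strong maximum principle gives $\scal\equiv0$ on $M\times(0,T]$. In that case the flow is Ricci flat and static, and $X=(M,g(T))$. If $M$ is homeomorphic to a torus, then it is spin and enlargeable. By Gromov--Lawson \cite{GL}, the metric $g(T)$ is then flat, and hence so is $X$.

(ii) By Theorem~\ref{thm:main}, $\scal(g(t))\geq n(n-1)$ for all $t$. Applying the maximum principle from time $s$ and letting $s\to0$, we obtain
\begin{equation}\label{eqn:scalsphere}
\scal(g(t))\geq\frac{n(n-1)}{1-2(n-1)t}.
\end{equation}
The right-hand side is the scalar curvature of the shrinking sphere $h(t)=(1-2(n-1)t)g_{\mathbb S^n}$.

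Let $f:X\to\mathbb S^n\subset\R^{n+1}$ be $1$-Lipschitz and of non-zero degree. For small $s$, define
\[
\hat f_s(x):=\int_MH(x,s;z,s^2)f(z)\,d\mu_{s^2}(z).
\]
By Lemma~\ref{lma:basic}(i), $|f(x)-f(z)|\leq d_{s^2}(x,z)+Cs$. Hence for each unit vector $e$, the function $\langle f,e\rangle$ differs by at most $Cs$ from
\[
x\mapsto\inf_z\big\{\langle f(z),e\rangle+d_{s^2}(x,z)\big\},
\]
which is $1$-Lipschitz with respect to $g(s^2)$. Along a closed Ricci flow, the heat equation preserves Lipschitz constants. In time $\tau$ it also turns a function bounded by $a$ into one with gradient at most $a/\sqrt{2\tau}$. It follows that $\hat f_s$ is $(1+C\sqrt s)$-Lipschitz with respect to $g(s)$. Moreover $|\hat f_s-f|\leq C\sqrt s$ by \eqref{eqn:Gauss}. Thus
\[
f_s:=\hat f_s/|\hat f_s|:(M,g(s))\to(\mathbb S^n,h(s))
\]
is smooth, homotopic to $f$, and $(1+C\sqrt s)$-Lipschitz.

Let $F_s(t):(M,g(t))\to(\mathbb S^n,h(t))$ be the harmonic map heat flow starting from $f_s$ at time $s$. Let $\varphi$ be the largest eigenvalue of $F_s^*h$ with respect to $g$. By \cite[Lemma 3.2]{FLS}, which refines a computation of Bamler--Brendle \cite{BB},
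\[
\Box\varphi\leq\varphi(\varphi-1)_+\scal(h(t))
\]
in the barrier sense. So for small $s$, the flow exists up to $t_1:=\min\{T,\frac1{4(n-1)}\}$ and satisfies $\varphi\leq1+C\sqrt s$. By interior estimates, along a sequence $s\to0$ we obtain smooth $1$-Lipschitz maps
\[
F(t):(M,g(t))\to(\mathbb S^n,h(t)),\qquad0<t\leq t_1,
\]
of non-zero degree.

The manifold $M$ is spin, since this condition is topological. By \eqref{eqn:scalsphere} and Llarull's theorem \cite{Llarull}, each $F(t)$ is an isometry. Letting $t\to0$, we see that $X$ is isometric to the unit sphere. Then $f$ is a surjective $1$-Lipschitz map from a compact metric space to itself, and such a map is an isometry \cite[Theorem 1.6.15]{BBI}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bamler2016}
Bamler, R. H., {\sl A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. {\bf 23} (2016), 325--337.

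\bibitem{BB}
Bamler, R. H.; Brendle, S., {\sl A comparison principle for solutions to the Ricci flow}, Math. Res. Lett. {\bf 22} (2015), 983--988.

\bibitem{BCW}
Bamler, R. H.; Cabezas-Rivas, E.; Wilking, B., {\sl The Ricci flow under almost non-negative curvature conditions}, Invent. Math. {\bf 217} (2019), 95--126.

\bibitem{BBI}
Burago, D.; Burago, Y.; Ivanov, S., {\sl A course in metric geometry}, Grad. Stud. Math. {\bf 33}, Amer. Math. Soc., 2001.

\bibitem{BG}
Burkhardt-Guim, P., {\sl Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. {\bf 29} (2019), 1703--1772.

\bibitem{CLL}
Chan, P.-Y.; Lavoyer, L.; Lee, M.-C., {\sl Weak stability of Ricci flow with almost WPIC1 curvature}, arXiv:2611.16910.

\bibitem{CTY}
Chau, A.; Tam, L.-F.; Yu, C., {\sl Pseudolocality for the Ricci flow and applications}, Canad. J. Math. {\bf 63} (2011), 55--85.

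\bibitem{CC96}
Cheeger, J.; Colding, T. H., {\sl Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. {\bf 144} (1996), 189--237.

\bibitem{CC97}
Cheeger, J.; Colding, T. H., {\sl On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. {\bf 46} (1997), 406--480.

\bibitem{Colding}
Colding, T. H., {\sl Ricci curvature and volume convergence}, Ann. of Math. {\bf 145} (1997), 477--501.

\bibitem{Deng}
Deng, J., {\sl Curvature-dimension condition meets Gromov's $n$-volumic scalar curvature}, SIGMA {\bf 17} (2021), Paper No. 013.

\bibitem{DSS}
Deruelle, A.; Schulze, F.; Simon, M., {\sl On the regularity of Ricci flows coming out of metric spaces}, J. Eur. Math. Soc. {\bf 24} (2022), 2233--2277.

\bibitem{FLS}
Flower, L.; Lee, M.-C.; Schulze, F., {\sl Uniqueness of Ricci flows from singular initial data}, arXiv:2611.06814.

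\bibitem{Gray}
Gray, A., {\sl The volume of a small geodesic ball of a Riemannian manifold}, Michigan Math. J. {\bf 20} (1974), 329--344.

\bibitem{Gromov2014}
Gromov, M., {\sl Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. {\bf 12} (2014), 1109--1156.

\bibitem{Gromov101}
Gromov, M., {\sl 101 questions and problems around scalar curvature}, preprint, 2017.

\bibitem{GromovDozen}
Gromov, M., {\sl A dozen problems, questions and conjectures about positive scalar curvature}, in Foundations of Mathematics and Physics One Century After Hilbert, Springer, 2018, 135--158.

\bibitem{GL}
Gromov, M.; Lawson, H. B., {\sl Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. {\bf 111} (1980), 209--230.

\bibitem{Hamilton}
Hamilton, R. S., {\sl A compactness property for solutions of the Ricci flow}, Amer. J. Math. {\bf 117} (1995), 545--572.

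\bibitem{KLP}
Kapovitch, V.; Lytchak, A.; Petrunin, A., {\sl Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. {\bf 23} (2021), 29--62.

\bibitem{Lai}
Lai, Y., {\sl Ricci flow under local almost non-negative curvature conditions}, Adv. Math. {\bf 343} (2019), 353--392.

\bibitem{LP}
Lebedeva, N.; Petrunin, A., {\sl Curvature tensor of smoothable Alexandrov spaces}, Geom. Topol. {\bf 28} (2024), 3869--3907.

\bibitem{LeeTam}
Lee, M.-C.; Tam, L.-F., {\sl Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.

\bibitem{LeeToppingLimits}
Lee, M.-C.; Topping, P. M., {\sl Metric limits of manifolds with positive scalar curvature}, arXiv:2203.01223.

\bibitem{LeeToppingPIC1}
Lee, M.-C.; Topping, P. M., {\sl Manifolds with PIC1 pinched curvature}, Geom. Topol. {\bf 29} (2025), 4767--4798.

\bibitem{Llarull}
Llarull, M., {\sl Sharp estimates and the Dirac operator}, Math. Ann. {\bf 310} (1998), 55--71.

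\bibitem{MY}
Mazurowski, L.; Yao, X., {\sl Scalar curvature under weak limits of manifolds}, arXiv:2605.03136.

\bibitem{Perelman}
Perelman, G., {\sl The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Schoen}
Schoen, R., {\sl The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation}, Comm. Pure Appl. Math. {\bf 41} (1988), 317--392.

\bibitem{ST}
Simon, M.; Topping, P. M., {\sl Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. {\bf 25} (2021), 913--948.

\bibitem{TianWang}
Tian, G.; Wang, B., {\sl On the structure of almost Einstein manifolds}, J. Amer. Math. Soc. {\bf 28} (2015), 1169--1209.

\bibitem{WXZZ}
Wang, J.; Xie, Z.; Zhu, B.; Zhu, X., {\sl Positive scalar curvature meets Ricci limit spaces}, Manuscripta Math. {\bf 175} (2024), 943--969.

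\end{thebibliography}

\end{document}
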